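# Reed–Solomon decoding at capacity: the optimal exponent for worst-case errors, and near-linear time over every field for random errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brakensiek, Chen, Putterman, Zhang and Zheng showed that Reed–Solomon codes of rate $R$ over prime fields can be list decoded from agreement $R+\delta$ in polynomial time. We improve this in two ways.

1. We reduce the exponent of the running time and list size to $O(\delta^{-1}e^{H(R+\delta)/\delta})$, uniformly in all parameters. Among uniform bounds this is optimal up to a factor $O(\delta^{-3})$.
2. If each error value carries a sufficiently large constant amount of randomness, we decode up to capacity in near-linear time, for every evaluation set over every finite field. This includes characteristic two, where worst-case lists can be superpolynomial.

## 1. Introduction

Let $F=\mathbb F_q$ have characteristic $p$, and let $\alpha_1,\dots,\alpha_n\in F$ be distinct, with $n\ge2$. The Reed–Solomon code encodes a polynomial $P$ of degree less than $k$ as $P(\alpha)=(P(\alpha_i))_{i\le n}$. Throughout, $1\le k\le Rn$ with $R<1$. Write

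$$H(a)=-a\ln a-(1-a)\ln(1-a),\qquad \mathrm{KL}(a\|\pi)=a\ln\frac a\pi+(1-a)\ln\frac{1-a}{1-\pi}.$$

### Previous results

Guruswami and Sudan [GS99] list decode from agreement fraction $\sqrt R$, the Johnson bound, over any field.

**Large characteristic.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] reach agreement $R+\delta$ over prime fields with $q\ge C(R,\delta)n$. Their extension to all rates uses a reduction of Alrabiah, Goyal and Guruswami. At fixed rate, their proof gives time and list size $q^{c}$ with $c=(1/\delta)^{\Theta(1/\delta)}$.

Jeronimo [Jer26] allows every prime $q\ge n$, treats list recovery, and bounds the list by $n^{O_\delta(1)}$ for fixed $\delta$. Harsha, Kumar and Saptharishi [HKS26] give a simplified treatment for all $p>k$. Dao, Kominers and Thaler [DKT26] also give polynomial bounds at every fixed gap. I was unable to consult their text. As I recall it, they obtain an exponent $e^{O(1/\delta)}$ and time polynomial in $\log q$, and I claim neither feature as new.

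**Obstructions.** In small characteristic, worst-case lists can have size $n^{\Omega(\log n)}$ just beyond the Johnson bound [AGG26, Zhu26]. Over prime fields, the exponent of the list size must tend to infinity as $\delta\to0$ [AGG26].

**Random errors.** Interleaved Reed–Solomon codes can be decoded from random errors nearly up to capacity [BKY03]. Brakensiek, Chen, Dhar and Zhang [BCDZ25] introduced a model mixing random and adversarial errors, and decoded interleaved, folded and multiplicity codes in it. For ordinary Reed–Solomon codes on arbitrary evaluation sets, I know of no earlier efficient algorithm for random errors that improves on the worst-case decoding radii above by a constant.

### New results

**Theorem 1 (worst-case errors).** Let $p\ge k$, let $S_1,\dots,S_n\subseteq F$ have size at most $\ell$, and let $0<a\le1$. Suppose an integer $s\ge \ell/a$ and a number $\varepsilon\in(0,1]$ satisfy

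$$R\ln s+\varepsilon\le \mathrm{KL}(a\,\|\,\ell/s).\tag{1}$$

Then at most $(n\ell)^{O(s/\varepsilon)}$ polynomials $P$ of degree less than $k$ have $P(\alpha_i)\in S_i$ for at least $an$ indices $i$. They can be found deterministically in time $(n\ell)^{O(s/\varepsilon)}(\log q)^{O(1)}$. The implied constants are absolute, so all parameters may depend on $n$.

For $\ell=1$, the quantity $\mathrm{KL}(a\|1/s)/\ln s$ is the list-decoding capacity of an alphabet of size $s$. So the exponent is governed by the alphabet size at which a random code would achieve the same rate and radius.

**Corollary 2.** Let $a=R+\delta\le1$ with $\delta>0$.

1. For $p\ge k$, the conclusion of Theorem 1 holds with exponent $O(\delta^{-1}\ell^{a/\delta}e^{H(a)/\delta})$. For list decoding ($\ell=1$) this is $O(2^{1/\delta}/\delta)$ at every rate.
2. Fix $R$. For every sufficiently small $\delta$, some prime-field code of rate at most $R$ has a list of size at least $n^{\delta^2e^{H(a)/\delta}/11}$ at agreement $a$.
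3. Fix $R$ and $c>0$. Let $n=q=p\to\infty$, $k=\lfloor Rn\rfloor$ and $\delta=cH(R)/\ln p$. If $c>1$, list decoding takes time $\exp(n^{1/c+o(1)})$. If $c<1$, some list has size $\exp(\Omega(n))$.

Part 1 strengthens the main theorem of [BCPZZ26]. Part 2 shows that the constant $H(a)$ cannot be lowered in a uniform bound. Part 3 shows that full-length codes attain the true $p$-ary capacity, including its second-order term, with subexponential lists and time.

**Theorem 3 (random errors, every field).** For every $\delta\in(0,1)$ there are a constant $C$ and a deterministic decoder with the following properties, for every finite field, every evaluation set of size $n\ge C$, and every $k$.

The decoder uses $Cn(\log n)^{O(1)}$ field operations, with an absolute exponent.

Let $\deg P<k$, and let $E\subseteq[n]$ satisfy $|E|\le n-k-\delta n$. Let $z\in F^n$ be a random vector that vanishes outside $E$ and satisfies

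$$\Pr[z_i=v\mid z_1,\dots,z_{i-1}]\le\theta\qquad(i\in E,\ v\in F).$$

Then, except with probability $(C\theta)^{n/C}$, the decoder returns $P$ on every word that differs from $P(\alpha)+z$ in $b$ places, provided

$$|E|+2b\le n-k-\delta n.\tag{2}$$

The decoder is not told $E$, $b$ or the distribution of $z$.

Thus a random error at an unknown position costs asymptotically no more than an erasure. Condition (2) is optimal apart from the term $\delta n$, since $|E|+2b\le n-k$ is necessary even for erasures. Three special cases are worth noting.

- On the $q$-ary symmetric channel, condition on the error positions and take $\theta=1/(q-1)$. Every Reed–Solomon code therefore approaches capacity with a near-linear-time decoder.
- If $q=2^u$ and bits are flipped independently with a common probability at most $1/2$, one can take $\theta=1/u$.
- An adversary may choose the error positions and, at each one, a set of $\lceil 2C\rceil$ error values from which one is drawn at random.

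**Scope.** The codes in Corollary 2(2) have length about $e^{H(a)/\delta}$. They do not exclude a bound $C(\delta)n^{c}$ with a smaller exponent and a huge constant. Theorem 3 is not a worst-case theorem, and by the obstructions above it has no worst-case list-decoding analogue. Its constant is far too large for practice.

**Methods.** The local vanishing condition, and the use of weighted simplices to count monomials, come from [BCPZZ26]. Our choice of interpolation space and our count of conditions give the sharp constant. For Theorem 3 we show that a suitable $F(X)$-span of interpolants contains a power of $Y_0-P$. The derivatives can then be removed by Gaussian elimination, and no differential equation has to be solved.

## 2. Interpolation

In this section $F$ is any field. Fix integers $s\ge2$ and $\lambda\ge1$, and put

$$r=\lambda(s-1),\qquad h=(\lambda s)^3,\qquad w=rh.$$

Identify a vector $Y=(Y_0,\dots,Y_{r-1})$ with the truncated series $\sum_jY_jZ^j \bmod Z^r$. The Hasse derivatives of $P$ are defined by $P(X+Z)=\sum_jP^{[j]}(X)Z^j$. For $Q\in F[X,Y]$ write

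$$Q[P]=Q(X,P(X+Z))=Q(X,P^{[0]},\dots,P^{[r-1]}).$$

For $c\in\mathbb Z_{\ge0}^r$ let $|c|=\sum_j c_j$ and $\omega(c)=\sum_j(\lambda+j)c_j$. Let $W$ be the span of the monomials $Y^c$ with $\omega(c)\le w$, and let $N=\dim W$. Define a weighted degree on $W[X]$ by $\operatorname{wdeg}(X^iY^c)=i+k|c|$.

Say that $Q$ has *contact $m$ at $(\alpha,y)$* if

$$Q\bigl(\alpha+T,\;y+(T+Z)U\bigr)\equiv0\pmod{T^m}\tag{3}$$

in $F[T,U_0,\dots,U_{r-1}]$. In coordinates, the substitution is

$$Y_0=y+TU_0,\qquad Y_j=U_{j-1}+TU_j\quad(j\ge1).$$

This is the local condition of [BCPZZ26] after a change of variables.

**Lemma 4.** Suppose $\deg P<k$ and $Q$ has contact $m$ at $(\alpha_i,P(\alpha_i))$ for $A$ indices $i$. If $\operatorname{wdeg}Q<mA$, then $Q[P]=0$.

*Proof.* Write $P=P(\alpha_i)+(X-\alpha_i)P_1$ and $T=X-\alpha_i$. Then

$$P(X+Z)=P(\alpha_i)+(T+Z)P_1(X+Z).\tag{4}$$

Substituting $U=P_1(X+Z)$ in (3) shows that $(X-\alpha_i)^m$ divides $Q[P]$. Also $\deg Q[P]\le\operatorname{wdeg}Q<mA$. ∎

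**Proposition 5.** Let $|S_i|\le\ell$ for all $i$, let $m\ge0$ be an integer, and put

$$\kappa=\ln\Bigl(1+\frac\ell s\bigl(e^{m/h}-1\bigr)\Bigr).$$

There is a nonzero $Q\in W[X]$ that has contact $m$ at $(\alpha_i,y)$ for all $i$ and all $y\in S_i$, and satisfies

$$\operatorname{wdeg}Q\le h\,(k\ln s+n\kappa+6n/\lambda).$$

*Proof.* **Lattice counts.** Let $N(u)$ count the $c$ with $\omega(c)\le u$. Let $N'(u)$ count those with $\omega(c)+|c|\le u$. The two systems of weights are $\lambda,\dots,\lambda s-1$ and $\lambda+1,\dots,\lambda s$. If the first has product $\Pi$, then the second has product $s\Pi$. Each has sum at most $(\lambda s)^2$.

Attach a unit cube to each lattice point and compare with simplices. Writing $u_+=\max(u,0)$, we get

$$\frac{u_+^r}{r!\,\Pi}\le N(u)\le\frac{(u+(\lambda s)^2)_+^r}{r!\,\Pi},\qquad N'(u)\le\frac{(u+(\lambda s)^2)_+^r}{r!\,s\Pi}.$$

Put $\eta=(\lambda s)^2/h=1/(\lambda s)\le1/2$. Using $w=rh$ and $N=N(w)$, we obtain for every real $v$

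$$e^{-\eta}\Bigl(1+\frac vw\Bigr)_+^r\le\frac{N(w+v)}N\le e^{\eta+v/h},\qquad \frac{N'(w+v)}N\le\frac{e^{\eta+v/h}}s.\tag{5}$$

**Unknowns.** Exactly $N(w-i(\lambda+j))$ monomials of $W$ have $c_j\ge i$. By (5) and the bound $\sum_{i\ge1}e^{-i\gamma}\le1/\gamma$,

$$\sum_{\omega(c)\le w}|c|\le Ne^\eta\sum_{j<r}\frac h{\lambda+j}\le Nhe^\eta\Bigl(\ln s+\frac1\lambda\Bigr)\le Nh\Bigl(\ln s+\frac3\lambda\Bigr).$$

The last step uses $e^\eta-1\le2\eta$ and $\ln s+1\le s$.

Let $t=\lfloor h(k\ln s+n\kappa+6n/\lambda)\rfloor$. The elements of $W[X]$ of weighted degree at most $t$ form a space of dimension at least

$$N(t+1)-k\sum_{\omega(c)\le w}|c|\;>\;nNh(\kappa+3/\lambda).$$

It therefore suffices to enforce all the contacts at one point $\alpha$ using at most $Nh(\kappa+3/\lambda)$ homogeneous linear conditions.

**Conditions.** Let $J=\lceil h\kappa\rceil$. We impose two groups of conditions.

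First, in $Q(\alpha+T,Y)$, set to zero the coefficient of every $T^iY^c$ with $\omega(c)-i>w-J$. The number of these conditions is

$$\sum_{i=1}^J\bigl(N-N(w-i)\bigr)=(J+1)N-\sum_{i\ge0}N(w-i)+\sum_{i>J}N(w-i).$$

By (5) and $\sum_{i\ge0}(1-i/w)_+^r\ge w/(r+1)$, this is at most

$$N\Bigl(J+1-e^{-\eta}\frac{hr}{r+1}+he^{\eta-J/h}\Bigr).\tag{6}$$

Now give $T$ weight $-1$, give $Y_j$ weight $\lambda+j$, and give $U_j$ weight $\lambda+j+1$. The first group says that $Q(\alpha+T,Y)$ has weight at most $w-J$. The substitution (3) does not increase weight. So every monomial $T^iU^c$ that it produces satisfies $\omega(c)+|c|\le w-J+i$.

Second, for each of the at most $\ell$ values $y$, set to zero the coefficients of these monomials with $i<m$. This enforces (3). The number of these conditions is at most

$$\ell\sum_{i=0}^{m-1}N'(w-J+i)\le Nhe^{\eta-J/h}\cdot\frac\ell s\bigl(e^{m/h}-1\bigr).\tag{7}$$

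The last term of (6) and the right side of (7) add up to $Nhe^{\eta+\kappa-J/h}\le Nhe^\eta$. The total number of conditions is thus at most

$$Nh\Bigl(\kappa+\frac2h+(e^\eta-e^{-\eta})+\frac1{r+1}\Bigr).$$

The three terms after $\kappa$ are at most $1/(4\lambda)$, $3/(2\lambda)$ and $1/\lambda$. Their sum is less than $3/\lambda$. ∎

## 3. Worst-case errors

We need to solve $Q[P]=0$ with bounds that are uniform in $r$, even when the degree of $Q$ exceeds $p$. We use the Taylor recursion of Kopparty [Kop15], with degree control in the spirit of [Jer26]. We combine it with the following algorithmic form of the zero-pattern bound of Rónyai, Babai and Ganapathy [RBG01].

**Lemma 6.** Let $f_1,\dots,f_M$ be polynomials over $F$ in $v$ variables, of degree at most $\Delta$, where $\Delta\ge1$. With $(M\Delta+1)^{O(v)}$ field operations one can compute a family of at most $(M\Delta+1)^v$ sets that contains $\{i:f_i(\zeta)=0\}$ for every point $\zeta$ over every extension of $F$.

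*Proof.* Start with the family $\{\emptyset\}$ and process the polynomials in order. At step $j$, replace each current set $\sigma$ by the two sets $\sigma$ and $\sigma\cup\{j\}$. Sort the sets by increasing size, and put $g_\sigma=\prod_{i\in[j]\setminus\sigma}f_i$. Discard $\sigma$ if $g_\sigma$ lies in the $F$-span of the earlier $g_\tau$.

Suppose $\sigma=\{i\le j:f_i(\zeta)=0\}$. Then $g_\sigma(\zeta)\ne0$. Every earlier $\tau$ omits an element of $\sigma$, so $g_\tau(\zeta)=0$. Hence $\sigma$ survives.

The surviving $g_\sigma$ are linearly independent and have degree at most $M\Delta$. This gives both bounds. ∎

**Lemma 7.** Let $F=\mathbb F_q$ with $p\ge k>3r$, and let $Q\in F[X,Y]$ be nonzero of total degree less than $B$. Consider the $P$ with $\deg P<k$, $Q[P]=0$, and $P(\alpha_i)\in S_i$ for at least $k$ indices. There are at most $(n\ell B)^{O(r)}$ of them, and they can be found deterministically in time $(n\ell B)^{O(r)}(\log q)^{O(1)}$.

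*Proof.* **A chain of equations.** Starting from $Q$, repeatedly replace the current polynomial $G$ as follows, until it no longer involves $Y$.

- If some $\partial G/\partial Y_j$ is nonzero, take the largest such $j$ and pass to that derivative.
- Otherwise $G\in F[X,Y_0^p,\dots,Y_{r-1}^p]$. Since $F$ is perfect, we can write $G=\sum_{i<p}X^iG_i^p$. Pass to any nonzero $G_i$.

The $Y$-degree drops at every step, and the total degree does not increase. So there are fewer than $B$ steps, and the chain ends in a nonzero element of $F[X]$.

A step of the second kind preserves every solution $P$, because $1,X,\dots,X^{p-1}$ are linearly independent over $F[X^p]$. Hence for each solution $P$ of $Q$ there is a step of the first kind, from $G$ to $G'=\partial G/\partial Y_j$, with

$$G[P]=0,\qquad G'[P]\ne0.$$

It suffices to treat one such step. By the choice of $j$, each $Y_u$ with $u>j$ occurs in $G$ only through $Y_u^p$.

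**The recursion.** Expand the identity $G[P](X+T)=0$ using

$$P^{[u]}(X+T)=\sum_{v\ge0}\binom{u+v}uP^{[u+v]}(X)\,T^v.$$

Fix $l$ with $3r\le l<k$, and consider the coefficient of $T^{l-j}$. Each of its terms is a monomial of degree less than $B$ in $X$ and in factors $P^{[u+v]}$. In such a term every $u$ is less than $r$, and the $v$'s sum to at most $l-j$.

If a factor has $u>j$, it occurs as a $p$-th power. Then $v\le l/2$, and so $u+v<l$. If a factor has $u\le j$, then $u+v\le l$, with equality only when $u=j$ and $v=l-j$. The coefficient therefore has the form

$$\binom lj\,G'[P]\,P^{[l]}+\bigl(\text{a polynomial in }X,P^{[0]},\dots,P^{[l-1]}\bigr).$$

Since $l<p$, the binomial coefficient is nonzero. Solving successively for $P^{[l]}$ gives polynomials $\Phi_l$ over $F$, independent of $P$, such that

$$P^{[l]}=\Phi_l(\zeta_P),\qquad\zeta_P=\bigl(X,P^{[0]},\dots,P^{[3r-1]},1/G'[P]\bigr)\in F(X)^{3r+2}.$$

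For $l<3r$, let $\Phi_l$ be the corresponding variable.

**Degrees.** For $l\ge3r$ put $\nu_l=l-3r+1$. We show by induction that $\deg\Phi_l\le B(2\nu_l-1)$.

Take a term of the recursion whose factors of index at least $3r$ have indices $l_1,\dots,l_b$, listed with multiplicity. It contributes degree at most $B+B\sum_i(2\nu_{l_i}-1)$. For $b\le1$ the claim follows because all these indices are less than $l$. For $b\ge2$, each $l_i=u_i+v_i$ satisfies $\nu_{l_i}\le v_i-2r$. Hence $\sum_i\nu_{l_i}\le l-4r\le\nu_l$, and the claim follows again.

Thus $\deg\Phi_l\le2kB$. Dense arithmetic with truncated power series computes all the $\Phi_l$ in $(kB)^{O(r)}$ operations.

**Agreement sets.** For each $i$ and each $y\in S_i$ put

$$f_{i,y}=\sum_{l<k}\Phi_l\cdot(\alpha_i-X)^l-y.$$

By Taylor's formula, $f_{i,y}(\zeta_P)=P(\alpha_i)-y$. These are at most $n\ell$ polynomials of degree at most $3kB$ in $3r+2$ variables.

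Lemma 6 yields $(n\ell B)^{O(r)}$ sets. For each relevant $P$, one of them is $\{(i,y):y\in S_i,\ P(\alpha_i)=y\}$. This set determines $P$ by interpolation. We interpolate from every set and test the result. ∎

**Proof of Theorem 1.** Put $\pi=\ell/s$. Condition (1) forces $\pi<a$, so $s\ge2$. It also forces $R<a$, because $\mathrm{KL}(a\|\pi)\le a\ln s$. So every polynomial sought has at least $k$ agreements.

Take $\lambda=\lceil8/\varepsilon\rceil$, so that $r=O(s/\varepsilon)$. If $k\le3r$, interpolate through every choice of $k$ input pairs and test the results. Assume from now on that $k>3r$. Then $\lambda s\le2r\le n$.

Consider

$$f(\mu)=a\mu-\ln(1-\pi+\pi e^\mu).$$

Elementary calculus gives $\sup_{\mu\ge0}f(\mu)=\mathrm{KL}(a\|\pi)$. It also gives $|f'|\le1$ and $f'(\mu)\le se^{-\mu}$. So restricting to $\mu\le\ln(\lambda s)$ loses at most $1/\lambda$. Rounding down to a multiple of $1/h$ loses less than another $1/\lambda$. Hence some integer $m$ with $0\le m\le h\ln(\lambda s)\le n^4$ satisfies

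$$f(m/h)>\mathrm{KL}(a\|\pi)-2/\lambda\ge R\ln s+6/\lambda.$$

Since $f(m/h)=am/h-\kappa$, Proposition 5 gives a nonzero $Q\in W[X]$ with contact $m$ at all input pairs and with $\operatorname{wdeg}Q<man$.

We find such a $Q$ by trying each $m\le n^4$ and solving a linear system. The system has size $n^{O(r)}$, because $N\le(w+1)^r$ and $\ell<s\le n$. By Lemma 4, every polynomial sought satisfies $Q[P]=0$. Apply Lemma 7 with $B=n^5$. ∎

**Proof of Corollary 2.** For part 1, take $\varepsilon=\delta$ and

$$s=\Bigl\lceil\exp\Bigl(1+\frac{H(a)+a\ln\ell}\delta\Bigr)\Bigr\rceil.$$

Since $H(a)\ge a\ln(1/a)$ and $\delta\le a$, we have $s\ge\ell/a$. Moreover,

$$\mathrm{KL}(a\|\ell/s)\ge a\ln(s/\ell)-H(a)\ge R\ln s+\delta.$$

This proves part 1. The case $c>1$ of part 3 follows, since there $e^{H(a)/\delta}=n^{1/c+o(1)}$.

The lower bounds use the classical averaging argument. Take $n=q=p$, $k=\lfloor Rp\rfloor$ and $A=\lceil ap\rceil$. For a uniformly random word, the expected number of codewords with exactly $A$ agreements is

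$$\binom pA\,p^{k-A}(1-1/p)^{p-A}\ge\exp\bigl(p\,(H(a)-\delta\ln p)-O(\ln p)\bigr).$$

This proves the case $c<1$ of part 3.

For part 2, put $s_*=e^{H(a)/\delta}$ and choose a prime $p\in[s_*/(2e),\,s_*/e]$. Then $H(a)-\delta\ln p\ge\delta$ and $\ln p\le1/\delta$. For small $\delta$, some list therefore has size at least

$$e^{\delta p/2}\ge n^{\delta^2p/2}\ge n^{\delta^2s_*/11}.\qquad∎$$

## 4. Random errors over every field

We now prove Theorem 3. Nothing in this section restricts the characteristic.

### 4.1 The spaces of interpolants

Use Section 2 with

$$\ell=\lambda=1,\qquad s=\lceil e^{16/\delta}\rceil,\qquad m=\lceil h\ln s\rceil.$$

Let $D$ be the largest total degree of a monomial in $W$. The numbers $m$, $N$ and $D$ depend only on $\delta$.

For a word $y\in F^n$ define:

- $M(y)$, the $F[X]$-module of all $Q\in W[X]$ with contact $m$ at every $(\alpha_i,y_i)$;
- $M_t(y)$, the set of its elements of weighted degree at most $t$;
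- $V_t(y)\subseteq W\otimes F(X)$, the $F(X)$-span of $M_t(y)$.

We use the same notation over extensions of $F$. These constructions commute with field extension, since $M_t(y)$ is the solution space of a linear system.

Here $\kappa\le\ln(1+e)<2$, so the degree bound of Proposition 5 is at most $h(k\ln s+8n)\le m(k+\delta n/2)$. Therefore, for every word over every extension field,

$$V_{t_0}(y)\ne0,\qquad\text{where } t_0=\lfloor m(k+\delta n/2)\rfloor.\tag{8}$$

Every submodule $\mathcal M\subseteq W[X]$ has a *reduced basis* $(Q_j)$, for example its shifted Popov basis. This means that

$$\operatorname{wdeg}\sum_jf_jQ_j=\max_j\,(\deg f_j+\operatorname{wdeg}Q_j)\qquad\text{for all } f_j\in F[X].$$

Let $\mathcal M_t$ be the set of elements of weighted degree at most $t$. Its $F(X)$-span has as a basis the $Q_j$ with $\operatorname{wdeg}Q_j\le t$. Counting the choices of the $f_j$ gives

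$$\dim_F\mathcal M_t-\dim_F\mathcal M_{t-1}=\dim_{F(X)}\operatorname{span}\mathcal M_t.\tag{9}$$

Finally, define operators $\sigma_u$ by $(\sigma_uQ)(Y)=Q((u+Z)Y)$. In coordinates, $Y_j\mapsto uY_j+Y_{j-1}$, with $Y_{-1}=0$. These operators commute with each other. They act on $W$ after any extension of scalars containing $u$, because

$$\sigma_uY^c=u^{|c|}Y^c+(\text{monomials of smaller weight }\omega).\tag{10}$$

**Lemma 8.** Over any field the following hold.

(a) If $y$ and $y'$ differ in at most $b$ places, then $V_t(y)\subseteq V_{t+mb}(y')$.

(b) If $\deg P<k$ and $Q\in V_t(y)$, then $Q(X,Y-P(X+Z))\in V_t(y+P(\alpha))$.

(c) If $\gamma$ is a scalar and $y'_i=(\alpha_i-\gamma)y_i$ for all $i$, then $\sigma_{X-\gamma}V_t(y')\subseteq V_{t+D}(y)$.

*Proof.* It suffices to treat elements of $M_t$.

For (a), multiply by $(X-\alpha_i)^m$ for each changed position $i$.

For (b), the translation preserves $W[X]$ and does not increase the weighted degree. By (4), it turns contact at $(\alpha_i,y_i)$ into contact at $(\alpha_i,y_i+P(\alpha_i))$.

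For (c), the operator raises the weighted degree by at most $D$. With $T=X-\alpha_i$, the required contact follows from the identity

$$(X-\gamma+Z)\bigl(y_i+(T+Z)U\bigr)=y_i'+(T+Z)\bigl(y_i+(X-\gamma+Z)U\bigr).\qquad∎$$

### 4.2 Indeterminate errors

Fix $E$ with $|E|\le n-k-\delta n$. Let $\Omega=F(\xi_1,\xi_2,\dots)$ be a rational function field in infinitely many indeterminates. Call $z\in\Omega^n$ *generic* if it vanishes outside $E$ and its entries on $E$ are algebraically independent over $F$. Any two generic words correspond under an isomorphism of the fields they generate. So $\dim V_t(z)$ is the same for all of them.

Put $g=\lfloor m\delta n/(4N)\rfloor$. For $n\ge C$ with $C$ large,

$$g\ge\max\{m,\ D,\ m\delta n/(8N)\}.$$

By (8), the generic dimensions at the $N+1$ thresholds $t_0,t_0+g,\dots,t_0+Ng$ lie in $\{1,\dots,N\}$. They are nondecreasing, so two consecutive ones are equal. Fix such thresholds $t$ and $t'=t+g$. Then

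$$V_t(z)=V_{t'}(z)\ne0\ \text{ for every generic }z,\qquad t'<m(k+\delta n).\tag{11}$$

The next proof follows the familiar principle that a Harder–Narasimhan filtration inherits the symmetries of the object it filters.

**Lemma 9.** The space $V=V_t(z)$ does not depend on the generic word $z$. It has a basis over $F(X)$, and it contains $Y_0^d$ for some $d\ge1$.

*Proof.* **Independence of $z$.** Suppose generic words $z$ and $z'$ differ in one place. Lemma 8(a) and (11) give $V_t(z)\subseteq V_{t+m}(z')=V_t(z')$. By symmetry the two spaces are equal.

Given any two generic words, choose $|E|$ indeterminates that occur in neither. Replace the entries of either word on $E$ by these indeterminates, one at a time. Every intermediate word is generic. So $V$ does not depend on $z$.

**Field of definition.** Take two generic words whose entries on $E$ are disjoint sets of indeterminates $\xi$ and $\xi'$. The reduced row echelon basis of $V$ has its entries in both $F(X,\xi)$ and $F(X,\xi')$. The intersection of these fields is $F(X)$.

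**Invariance.** Let $z$ be generic, and let $\gamma$ be an indeterminate that does not occur in $z$. The word $z'_i=(\alpha_i-\gamma)z_i$ is also generic. By Lemma 8(c) and (11),

$$\sigma_{X-\gamma}V=\sigma_{X-\gamma}V_t(z')\subseteq V_{t+D}(z)=V.$$

Let $Q\in V$, and let $\psi$ be a linear functional that vanishes on $V$. Then $\psi(\sigma_uQ)$ is a polynomial in $u$ with infinitely many roots $X-\gamma$, so it is zero. Consequently, if $L$ is an algebraic closure of $\Omega(X)$, the space $V\otimes L$ is invariant under $\sigma_u$ for every $u\in L$.

**A common eigenvector.** The $\sigma_u$ commute, so they have a common eigenvector $Q\ne0$ in $V\otimes L$. Let $Y^c$ be a monomial of largest weight $\omega$ in $Q$, and put $d=|c|$. By (10), $\sigma_uQ=u^dQ$ for all $u\in L$.

Let $v\in L[Z]$ have degree less than $r$ and constant term $v_0$. Factor $Z^r+v=\prod_{j=1}^r(u_j+Z)$. Then $\prod_ju_j=v_0$. Working modulo $Z^r$,

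$$Q(v)=Q\Bigl(\prod_j(u_j+Z)\Bigr)=v_0^{\,d}\;Q(1,0,\dots,0).$$

Since $L$ is infinite, $Q$ is a nonzero multiple of $Y_0^d$. Hence $Y_0^d\in V$.

Finally, the zero polynomial agrees with $z$ in at least $k+\delta n$ places. By Lemma 4 and (11), every element of $V$ vanishes at $Y=0$. So $d\ge1$. ∎

### 4.3 From indeterminate to random errors

**Lemma 10.** Let $z\in F^n$ be random as in Theorem 3. Then $Y_0^d\in V_{t'}(z)$, except with probability $(C\theta)^{n/C}$.

*Proof.* Let $\rho=\dim V$, and let $\xi$ be the generic word with entries $\xi_i$ on $E$. By Lemma 9 we may also regard $V$ as a space over $F(X)$. For a word $y$ supported on $E$, put

$$\varphi_\tau(y)=\dim\bigl(M_\tau(y)\cap V\bigr),$$

where the dimension is taken over the field of constants, $F$ or $\Omega$.

This is the nullity of a matrix with two kinds of rows. The rows expressing membership in $V$ have entries in $F$ and do not depend on $y$. Each position $i$ contributes at most $mN$ rows, because the substitution (3) maps $W[X]$ into $W[T]$, with $U$ in place of $Y$. The entries of these rows are polynomials of degree at most $D$ in $y_i$ alone.

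**A small loss of rank suffices.** By (9) and (11), $\varphi_{t'}(\xi)-\varphi_t(\xi)=g\rho$. Specialization cannot decrease nullity, so $\varphi_{t'}(z)\ge\varphi_{t'}(\xi)$. Suppose that

$$\varphi_t(z)<\varphi_t(\xi)+g.\tag{12}$$

Then $\varphi_{t'}(z)-\varphi_t(z)>g(\rho-1)$. So $\varphi_\tau(z)-\varphi_{\tau-1}(z)\ge\rho$ for some $\tau$ with $t<\tau\le t'$. Apply (9) to the module $M(z)\cap V$. It shows that $M_\tau(z)\cap V$ spans $V$. Hence $Y_0^d\in V\subseteq V_{t'}(z)$.

**The loss of rank is small.** In the matrix for $\varphi_t(\xi)$, replace $\xi_i$ by $z_i$ for one $i\in E$ at a time, in increasing order. Call a step *bad* if the rank drops. A step changes at most $mN$ rows, so the rank drops by at most $mN$.

Condition on the earlier steps, and fix a nonzero minor whose size is the current rank. It has degree at most $mND$ in $\xi_i$. So at most $mND$ values of $z_i$ make it vanish identically in the remaining indeterminates. The step is therefore bad with conditional probability at most $mND\theta$.

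If (12) fails, at least $j=\lceil g/(mN)\rceil\ge\delta n/(8N^2)$ steps are bad. This has probability at most

$$\binom nj(mND\theta)^j\le\Bigl(\frac{8e\,mN^3D}{\delta}\,\theta\Bigr)^j.$$

Take $C\ge8e\,mN^3D/\delta$. If $C\theta\le1$, the right side is at most $(C\theta)^{n/C}$. If $C\theta>1$, there is nothing to prove. ∎

### 4.4 The decoder

On input $y$:

1. Compute a reduced basis of $M(y)$. This gives all the nonzero spaces $V_\tau(y)$, which form a chain of at most $N$ spaces.
2. Intersect each space with $F(X)[Y_0]$. When the intersection is nonzero, compute the monic greatest common divisor of its elements.
3. Take the largest space for which this divisor $G$ has positive degree, and output the root of $G$. If the procedure does not produce a unique root of degree less than $k$, report failure.

**Correctness.** Assume the event of Lemma 10. Let $y$ differ from $P(\alpha)+z$ in $b$ places, where $b$ satisfies (2), and put $\tau=t'+mb$. Parts (b) and (a) of Lemma 8 give

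$$(Y_0-P)^d\in V_\tau(y).$$

By (2), $P$ agrees with $y$ in at least $n-|E|-b\ge k+\delta n+b$ places. By (11), $\tau<m(k+\delta n+b)$. So Lemma 4 gives $Q[P]=0$ for every $Q\in V_\tau(y)$.

The divisor computed for $V_\tau(y)$ is therefore a positive power of $Y_0-P$. The divisor computed for any larger space divides $(Y_0-P)^d$. Hence step 3 selects $G=(Y_0-P)^f$ for some $1\le f\le D$.

To extract $P$, write $f=f_1f_2$, where $f_1$ is a power of $p$ (possibly $1$) and $p\nmid f_2$. The coefficient of $Y_0^{f-f_1}$ in $G$ is $-f_2P^{f_1}$. Evaluate $P^{f_1}$ at every $\alpha_i$ and compare with $y_i^{f_1}$. Since the Frobenius map is injective, this identifies the correct positions. There are at least $k$ of them, so interpolation gives $P$.

**Running time.** Write $Q$ as a row vector in $F[X]^N$. Contact at position $i$ is a congruence

$$QB_i\equiv0\pmod{(X-\alpha_i)^m},$$

where the $N\times N$ polynomial matrix $B_i$ can be computed in $O_\delta(1)$ operations. Fast Chinese remaindering combines these congruences into one system modulo $\prod_i(X-\alpha_i)^m$.

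We use the following result of Neiger [Nei16]. For fixed $N$, consider $N$ homogeneous linear congruences in $N$ polynomial unknowns, with moduli of total degree $\Delta$. For any degree shifts, the shifted Popov basis of the solution module can be computed deterministically in $O_N(\Delta(\log\Delta)^{O(1)})$ field operations. With shifts $k|c|$, this carries out step 1 within the stated bound.

Steps 2 and 3 use Gaussian elimination and Euclid's algorithm on objects of size $O_\delta(1)$ over $F(X)$. They make $O_\delta(1)$ operations on rational functions of degree $O_\delta(n)$, each of which takes near-linear time. The final multipoint evaluation and interpolation also take near-linear time. This proves Theorem 3. ∎
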